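\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\far}{far}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainA}{Theorem \ref{thm:conductance}}
\newtheorem*{mainB}{Theorem \ref{thm:diffusion}}
\newtheorem*{mainC}{Theorem \ref{thm:moments}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{msc}{Mathematics Subject Classification (2020)}
\newtheorem*{keyws}{Keywords}

\title{Twisted indices and delocalization in the critical Chalker--Coddington model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Chalker--Coddington model of the quantum Hall transition is shown to be delocalized at its self-dual point. Its mean conductance across an annulus is bounded below by a constant which does not depend on the size. Its mean square displacement is at least diffusive on logarithmic average, up to a factor $\log\log t$. Both bounds come from half-integer indices of operators twisted by data of small variation.
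\end{abstract}

\begin{msc}
82B44, 81V70, 47B80, 19K56.
\end{msc}
\begin{keyws}
Chalker--Coddington model, quantum Hall transition, delocalization, twisted operators, coarse index theory.
\end{keyws}

\section*{Introduction}

This paper applies the twisting technique of coarse index theory to a problem about random operators: to prove that the network model of Chalker and Coddington \cite{CC} is delocalized at its critical point.

Recall that this is the standard model for the transition between two plateaus of the integer quantum Hall effect, see the survey \cite{KOK}. A particle moves along the edges of an oriented square lattice. At each vertex it turns left with amplitude $\cos\varphi$ and right with amplitude $i\sin\varphi$, and on each edge it picks up an independent, uniformly distributed phase. This defines a random unitary operator $U$. The model is expected to be localized for $\varphi\neq\pi/4$. At the self-dual point $\varphi=\pi/4$ it is expected to have a conductance of order one at all length scales and to spread diffusively.

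The rigorous results known to us concern other regimes. Asch, Bourget and Joye proved localization on cylinders \cite{ABJ1} and in the plane for $\varphi$ close to $0$ or $\pi/2$ \cite{ABJ2}. They also found absolutely continuous spectrum in the presence of an interface between the two chiralities \cite{ABJ3}. The variant with random $SU(2)$ matrices in place of phases can be related to classical percolation \cite{GLR,BCC}, but no such relation is available for the original model. We are not aware of an earlier proof of any form of delocalization for the homogeneous model at $\varphi=\pi/4$.

For quantum Hall Hamiltonians, Bellissard, van Elst and Schulz-Baldes \cite{BES} showed that a localization length has to diverge between two plateaus. Germinet, Klein and Schenker \cite{GKS} proved that at some energy of the random Landau Hamiltonian the time averaged moments of order $p>24$ grow at least like $T^{p/4-6}$; see \cite{PRR} for recent work on Chern insulators. This is half of the diffusive exponent $p/2$ for large $p$, and it gives no bound on the second moment or on the conductance.

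From now on $\varphi=\pi/4$. Let $g(\ell)$ be the mean Landauer conductance, in units of $e^2/h$, between the two boundary components of the annulus $\ell<|v|_\infty\le2\ell$. Our first result has the expected order of magnitude.

\begin{mainA}
For every integer $\ell\ge1$ we have $g(\ell)\ge10^{-7}$.
\end{mainA}

Let $M_p(t)$ be the disorder averaged $p$-th moment of the displacement after $t$ steps. Diffusion means $M_2(t)\asymp t$, in which case the sum in the next theorem is of order $\log T$.

\begin{mainB}
There is $c>0$ such that for all sufficiently large $T$
\[\sum_{t=1}^T\frac{M_2(t)}{t^2}\ge c\,\frac{\log T}{\log\log T}\,.\]
In particular, $\limsup_{t\to\infty}M_2(t)\,t^{-1}\log\log t>0$.
\end{mainB}

For the higher moments we obtain a bound at all times, with the diffusive coefficient of $p$ in the exponent.

\begin{mainC}
For every $p>3$ there is $c_p>0$ such that
\[\frac1T\sum_{t=1}^TM_p(t)\ge c_p\,T^{(p-3)/2}\qquad\text{for all }T\ge1\,.\]
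\end{mainC}

These are lower bounds only. We do not prove $M_2(t)\ge ct$, we do not determine the spectral type, and we make no claim about $\varphi\ne\pi/4$.

The method is taken from Wulff's work on coarse indices of twisted operators \cite{Wulff}. There, an operator of small propagation is shown to almost commute with a function of small variation \cite[Sections 5 and 8]{Wulff}. Twisting by a bundle is treated as a compression, which commutes with the functional calculus up to the variation of the bundle \cite[Section 4]{Wulff}. The resulting index does not change when the geometry is rescaled \cite[Section 6]{Wulff}.

The theorems of \cite{Wulff} cannot be quoted here, because we have no uniform control of the propagation of our operators. We use their mechanism at one finite scale, and on the event that little amplitude travels far. On this event a twisted operator has an index in $\frac12+\Z$, which is unchanged when the twist is moved to another place. Self-duality reverses its sign. If the indices at two places are independent, they therefore agree with probability at most $\frac12$. So the event cannot be too likely.

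Several ingredients are adapted from other sources. The trace of a logarithm as an invariant of almost commuting unitaries is due to Exel and Loring \cite{EL}. The index of Section \ref{sec:scattering} is a smooth version of Kitaev's flow \cite[Appendix C]{Kitaev}, applied to a scattering matrix in the spirit of \cite{FHA}. The index of Section \ref{sec:bulk} is a finite scale relative of the Floquet winding number \cite{RLBL,ST}. Section \ref{sec:escape} follows the chaining proof of the Rademacher--Menshov inequality, and the use of self-duality is modelled on critical planar percolation.

\tableofcontents

\section{The network model}\label{sec:model}

We begin by fixing the model and recording what averaging over the phases does to it. The letters $c,C$ denote positive absolute constants which may change from line to line, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

Call $(x,y)\in\Z^2$ even or odd according to the parity of $x+y$. Orient the horizontal edges of the square lattice from their odd to their even endpoint, and the vertical edges from their even to their odd endpoint. Let $\cE$ be the set of these oriented edges. An edge $e$ has a tail $e^-$ and a head $e^+$. It is continued by one edge $e_l$ turning left and one edge $e_r$ turning right. We locate each edge at its tail and put $d(e,e')=|e^--e'^-|_\infty$.

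For $Z\subseteq\cE$ let $\chi_Z$ be the projection onto $\ell^2(Z)$. Matrix elements are written $A(e,e')=\langle\delta_e,A\delta_{e'}\rangle$.

\begin{defn}
Let $(\omega_e)_{e\in\cE}$ be independent and uniformly distributed on the unit circle. The \emph{critical Chalker--Coddington model} is the random unitary $U=DS$ on $\ell^2(\cE)$, where
\[S\delta_e=\tfrac1{\sqrt2}(\delta_{e_l}+i\delta_{e_r})\,,\qquad D\delta_e=\omega_e\delta_e\,.\]
For $t\ge1$ we put $w_t(e,e')=\E|U^t(e,e')|^2$ and
\[\tau_t(r)=\sum_{e:\,d(e,e')\ge r}w_t(e,e')\,,\qquad M_p(t)=\sum_ed(e,e')^p\,w_t(e,e')\,.\]
\end{defn}

The translations by even vectors and the quarter turns about the centres of the squares preserve $S$, $d$ and the law of $D$. They generate a group which is transitive on $\cE$. Hence $\tau_t$ and $M_p$ do not depend on $e'$. They are also unchanged if we fix $e$ and sum over $e'$ instead, as one sees by summing over representatives of the four translation orbits.

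\begin{lem}[Self-duality]\label{lem:duality}
Let $\sigma$ be the reflection in a line $x=x_0$ with $x_0\in\Z$. Define $(\Theta\psi)(e)=\overline{\psi(\sigma e)}$ and $\omega^*_e=-i\,\overline{\omega_{\sigma e}}$. Then $\omega\mapsto\omega^*$ is measure preserving and $U(\omega^*)=\Theta U(\omega)\Theta^{-1}$.
\end{lem}
\begin{proof}
The reflection preserves the orientation of the edges and exchanges left and right. Thus $\Theta S\Theta^{-1}\delta_e=\frac1{\sqrt2}(\delta_{e_r}-i\delta_{e_l})=-iS\delta_e$.
\end{proof}

A matrix element of $U^t$ is a sum over paths, and each path contributes a monomial of degree $t$ in the phases. No complex conjugates occur, and different monomials are orthogonal. In particular, matrix elements of $U^t$ and $U^{t'}$ are orthogonal in $L^2(\omega)$ for distinct $t,t'\in\Z$. If $\E_Z$ denotes the conditional expectation given the phases in $Z\subseteq\cE$, then
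\begin{equation}\label{eq:killing}
\E_ZU^t=(\chi_ZU)^t\,,\qquad\E_ZU^{-t}=(U^*\chi_Z)^t\qquad(t\ge1)\,.
\end{equation}

For a finite set $\Lambda\subset\Z^2$, let $\Lambda^\circ$ be the set of edges with both endpoints in $\Lambda$. Let $\partial^-\Lambda$ and $\partial^+\Lambda$ be the sets of edges entering and leaving $\Lambda$. Their elements are called the \emph{links} of $\Lambda$. Every vertex is the head of two edges and the tail of two edges, so $|\partial^-\Lambda|=|\partial^+\Lambda|$.

\begin{defn}
The \emph{scattering matrix} $W_\Lambda\colon\ell^2(\partial^-\Lambda)\to\ell^2(\partial^+\Lambda)$ is
\begin{equation}\label{eq:W}
W_\Lambda=\sum_{n\ge0}\chi_{\partial^+\Lambda}\,S\,(\chi_{\Lambda^\circ}U)^n\chi_{\partial^-\Lambda}\,.
\end{equation}
\end{defn}

\begin{lem}\label{lem:W}
The series converges uniformly in $\omega$. Its sum is unitary and depends only on the phases in $\Lambda^\circ$. Moreover:
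\begin{enumerate}
\item If $\Lambda'\subseteq\Lambda$, $a\in\partial^-\Lambda\cap\partial^-\Lambda'$ and $b\in\partial^+\Lambda\cap\partial^+\Lambda'$, then $\E_{\Lambda'^\circ}W_\Lambda(b,a)=W_{\Lambda'}(b,a)$.
\item If $\sigma\Lambda=\Lambda$, then $W_\Lambda(\omega^*)=i\,\Theta W_\Lambda(\omega)\Theta^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that the contraction $\chi_{\Lambda^\circ}U\chi_{\Lambda^\circ}$ has an eigenvalue of modulus one. The eigenvector $\psi$ is then a finitely supported eigenvector of $U$. Let $v$ be the lexicographically largest endpoint of an edge in its support. Then $\psi$ vanishes on the edge above $v$ and on the edge to the right of $v$. One of them enters $v$ and the other leaves it. Both turning amplitudes are non-zero, so the eigenvalue equation forces $\psi$ to vanish on all four edges at $v$, a contradiction. Hence the spectral radius is less than one. Convergence is uniform because the phases in $\Lambda^\circ$ range over a compact torus.

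For $\xi\in\ell^2(\partial^-\Lambda)$ put $\psi=\sum_{n\ge1}(\chi_{\Lambda^\circ}U)^n\xi$. Then $S(\xi+\psi)=D^{-1}\psi+W_\Lambda\xi$. Comparing norms gives $\|W_\Lambda\xi\|=\|\xi\|$.

In the first assertion, a path which does not stay in $\Lambda'$ carries a positive power of a phase outside $\Lambda'^\circ$, and so it averages to zero. The second assertion follows by inserting $\Theta S\Theta^{-1}=-iS$ into \eqref{eq:W}.
\end{proof}

\begin{defn}
Let $A_\ell=\{v\in\Z^2\mid\ell<|v|_\infty\le2\ell\}$. Call a link of $A_\ell$ \emph{inner} if it has an endpoint of norm $\ell$, and \emph{outer} otherwise. The \emph{mean conductance} is
\[g(\ell)=\E\sum_{a\text{ inner}}\ \sum_{b\text{ outer}}|W_{A_\ell}(b,a)|^2\,.\]
\end{defn}

There are as many entering as leaving inner links. By unitarity, the transmission from the outer to the inner links has the same value.

\section{Functions of small variation and indices}\label{sec:variation}

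The first lemma is a version of the commutator estimates in \cite[Sections 5 and 8]{Wulff} in which finite propagation may fail by a Hilbert--Schmidt error. For an operator $A$ on $\ell^2(Y)$, where $Z\subseteq Y\subseteq\cE$, and for $r>0$ we write
\[\far_{Z,r}(A)^2=\sum_{\substack{d(e,e')\ge r\\ e\in Z\text{ or }e'\in Z}}|A(e,e')|^2\,.\]

\begin{lem}\label{lem:commutator}
Let $f\colon Y\to M_n(\C)$ vanish outside $Z$ and satisfy $\|f(e)-f(e')\|\le\lambda\,d(e,e')$. Then
\[\|[A\otimes1,f]\|\le18\lambda r\|A\|+2\|f\|_\infty\far_{Z,r}(A)\,.\]
\end{lem}
\begin{proof}
Tile the plane by half-open squares of side $r$, and let $Y_j$, $j\in\Z^2$, be the resulting pieces of $Y$. Let $f_j$ be the value of $f$ at some point of $Y_j$, chosen outside $Z$ if possible. Replacing $f$ by $\sum_jf_j\chi_{Y_j}$ changes the commutator by at most $2\lambda r\|A\|$ and turns it into
\[\sum_{j,k}\chi_{Y_j}A\chi_{Y_k}\otimes(f_k-f_j)\,.\]
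For each of the eight values of $k-j$ with $|k-j|_\infty=1$, the corresponding terms have mutually orthogonal initial spaces and mutually orthogonal ranges. Their sum has norm at most $2\lambda r\|A\|$. The remaining non-zero terms involve only matrix elements which occur in $\far_{Z,r}(A)$. Their sum has norm at most $2\|f\|_\infty\far_{Z,r}(A)$.
\end{proof}

\begin{defn}
A unitary $V$ is \emph{admissible} if $V-1$ is of trace class, $\det V=-1$ and $\|V-1\|<2$. Its \emph{index} is
\[\kappa(V)=\frac1{2\pi i}\tr\log V\in\tfrac12+\Z\,,\]
where $\log$ is the principal branch.
\end{defn}

The index is constant along paths of admissible unitaries which are continuous in trace norm. It is invariant under conjugation by unitaries, and it changes sign under conjugation by antiunitaries.

\begin{lem}\label{lem:half}
Let $V$ and $V'$ be independent random unitaries, and assume that $V$ has the same law as $\Theta V\Theta^{-1}$ for some antiunitary $\Theta$. Then the probability that both are admissible and have the same index is at most $\frac12$.
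\end{lem}
\begin{proof}
For $k\in\frac12+\Z$ the events $\kappa(V)=k$ and $\kappa(V)=-k$ are disjoint and equally likely. So each has probability at most $\frac12$. Now condition on $V'$.
\end{proof}

\section{The index of a twisted scattering matrix}\label{sec:scattering}

In this section a \emph{box} is a set $\Lambda=([x_1,x_2]\times[0,h])\cap\Z^2$. Its \emph{bottom links} are the edges between $(x,-1)$ and $(x,0)$, and we label them by $x$. Those with odd $x$ enter $\Lambda$, and those with even $x$ leave it. Scattering matrices are extended by zero whenever two of them are compared.

Fix $\ell$ and write $g=g(\ell)$. A \emph{contact} is a set $I$ of bottom links of the form $|x-x_I|\le\ell$ with $x_I\equiv\ell+1\bmod2$. To it we attach the box $B_I=[x_I-2\ell,x_I+2\ell]\times[0,\ell-1]$. Let $W_I$ be the matrix obtained from $W_{B_I}$ by keeping only the entries between bottom links.

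\begin{lem}\label{lem:contact}
For every box $\Lambda\supseteq B_I$ we have
\[\E\|(W_\Lambda-W_I)\chi_I\|_2^2\le g\,,\qquad\E\|\chi_I(W_\Lambda-W_I)\|_2^2\le g\,.\]
\end{lem}
\begin{proof}
Let $a\in I$ be an entering link. By Lemma \ref{lem:W}, the non-zero entries of $W_I\delta_a$ are conditional expectations of the corresponding entries of $W_\Lambda\delta_a$. Both $W_\Lambda$ and $W_{B_I}$ are unitary, so
\[\E\|(W_\Lambda-W_I)\delta_a\|^2=1-\E\|W_I\delta_a\|^2=\E\sum_b|W_{B_I}(b,a)|^2\,,\]
where $b$ runs over the links on the three other sides of $B_I$.

An even translation identifies $B_I$ with the top strip $[-2\ell,2\ell]\times[\ell+1,2\ell]$ of $A_\ell$. Under it the links in $I$ become inner links and the links $b$ become outer links. By Lemma \ref{lem:W} and Jensen's inequality, $\E|W_{B_I}(b,a)|^2\le\E|W_{A_\ell}(b,a)|^2$. Summing over $a$ and $b$ proves the first estimate. The second is the same argument for rows.
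\end{proof}

We twist by a phase which winds once along the bottom. For an integer $m\ge1$ and a real number $s$, let $f_s$ be $0$ on $(-\infty,s-m]$, $1$ on $[s+m,\infty)$ and linear in between. Let $\Lambda$ be a box whose bottom row contains $[s-m,s+m]$. Define $u_s=e^{2\pi if_s(x)}$ on the bottom links and $u_s=1$ on all other links, and put
\[V_\Lambda(s)=W_\Lambda u_sW_\Lambda^*u_s^*\qquad\text{on }\ell^2(\partial^+\Lambda)\,.\]

\begin{lem}\label{lem:detboundary}
We have $\det V_\Lambda(s)=-1$ and $\|V_\Lambda(s)-1\|=\|[W_\Lambda,u_s]\|$. If $s\in\Z$ and $\Lambda$ is symmetric about $x=s$, then $V_\Lambda(s)$ has the same law as $\Theta V_\Lambda(s)\Theta^{-1}$.
\end{lem}
\begin{proof}
The determinant is the product of $u_s$ over the odd $x$, divided by the product over the even $x$. The intervals $[x-1,x]$ with $x$ even cover exactly half of $[s-m,s+m]$, because $m$ is an integer. Hence
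\[\sum_{x\text{ even}}\bigl(f_s(x)-f_s(x-1)\bigr)=\tfrac12\,,\]
and the determinant is $-1$. The norm identity is clear. The last statement follows from $\Theta u_s\Theta^{-1}=u_s$ and Lemma \ref{lem:W}.
\end{proof}

\begin{thm}\label{thm:conductance}
For every integer $\ell\ge1$ we have $g(\ell)\ge10^{-7}$.
\end{thm}
\begin{proof}
Put $m=256\ell$ and consider the boxes
\begin{gather*}
\Lambda=[-5m,5m]\times[0,m]\,,\\
\Lambda_-=[-5m,-m]\times[0,m]\,,\qquad\Lambda_+=[m,5m]\times[0,m]\,.
\end{gather*}
Let $Z$ be the set of bottom links with $|x|\le4m$, and $Z_\pm$ the set of those with $|x\mp3m|\le m$. Let $\cG$ be the event
\[\far_{Z,4\ell}(W_\Lambda)\le\tfrac18\,,\qquad\|(W_\Lambda-W_{\Lambda_\pm})\chi_{Z_\pm}\|_2\le\tfrac1{16}\quad\text{for both signs.}\]

The set $Z$ is covered by $1026$ contacts $I$ with $B_I\subseteq\Lambda$. Each $Z_\pm$ is covered by $258$ contacts with $B_I\subseteq\Lambda_\pm$. The matrix $W_I$ has no entries between a link in $I$ and a link at distance $\ge4\ell$ from it. So Lemma \ref{lem:contact} gives
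\[\E\far_{Z,4\ell}(W_\Lambda)^2\le2\cdot1026\,g\,,\qquad\E\|(W_\Lambda-W_{\Lambda_\pm})\chi_{Z_\pm}\|_2^2\le4\cdot258\,g\,.\]
By Markov's inequality, $\cG$ fails with probability at most
\[(64\cdot2052+2\cdot256\cdot1032)\,g\le10^6g\,.\]

Assume now that $\cG$ holds. For $|s|\le3m$ the function $u_s-1$ on the links of $\Lambda$ vanishes outside $Z$, is bounded by $2$ and has Lipschitz constant $\pi/m$. Lemma \ref{lem:commutator} with $r=4\ell$ yields
\[\|V_\Lambda(s)-1\|\le\frac{72\pi}{256}+\frac12<1.4\,.\]
Therefore all these $V_\Lambda(s)$ are admissible, and $\kappa(V_\Lambda(-3m))=\kappa(V_\Lambda(3m))$.

Next we replace $\Lambda$ by $\Lambda_+$. Write $u=u_{3m}$. For an isometry $A$ from $\ell^2(Z_+\cap\partial^-\Lambda)$ to $\ell^2(\partial^+\Lambda\cup\partial^+\Lambda_+)$ put
\[V[A]=\bigl(1+A(u-1)A^*\bigr)u^*\,.\]
This is a unitary of determinant $-1$, and $\|V[A]-V[A']\|\le4\|A-A'\|$. For $A_0=W_\Lambda\chi_{Z_+}$ and $A_1=W_{\Lambda_+}\chi_{Z_+}$ we recover $V_\Lambda(3m)$ and $V_{\Lambda_+}(3m)$, extended by the identity.

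Since $\|A_0-A_1\|\le\frac1{16}$, the polar parts $A_\theta$ of $(1-\theta)A_0+\theta A_1$ form a path of isometries with $\|A_\theta-A_0\|\le\frac18$. Along this path $\|V[A_\theta]-1\|<1.9$. So $V_{\Lambda_+}(3m)$ is admissible and has the same index as $V_\Lambda(3m)$. The same argument applies to $\Lambda_-$.

Thus on $\cG$ the unitaries $V_{\Lambda_-}(-3m)$ and $V_{\Lambda_+}(3m)$ are admissible and have the same index. They are independent, because $\Lambda_-$ and $\Lambda_+$ are disjoint. By Lemmas \ref{lem:half} and \ref{lem:detboundary}, the probability of $\cG$ is at most $\frac12$. Hence $10^6g\ge\frac12$.
\end{proof}

\section{The index of a twisted Floquet Hamiltonian}\label{sec:bulk}

The conductance does not say how long the particle stays far from its starting point. To control the second moment we twist a different operator, the \emph{Floquet Hamiltonian} $H=\arg U$, where $\arg$ takes values in $(-\pi,\pi]$.

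The law of $U$ is invariant under multiplication by a constant phase. So the averaged spectral measure of each $\delta_e$ is the uniform measure on the circle. This has two consequences. First, $-1$ is almost surely not an eigenvalue of $U$, and therefore
\begin{equation}\label{eq:Hdual}
H(\omega^*)=-\Theta H(\omega)\Theta^{-1}\qquad\text{almost surely.}
\end{equation}
Second, the Fourier series
\begin{equation}\label{eq:Fourier}
H\delta_e=\sum_{t\ne0}\frac{i(-1)^t}{t}\,U^t\delta_e
\end{equation}
converges in mean square. Its terms are orthogonal entry by entry, so for finite $Z$
\begin{equation}\label{eq:farH}
\E\far_{Z,r}(H)^2\le4|Z|\sum_{t\ge1}\frac{\tau_t(r)}{t^2}\,.
\end{equation}

The twisting bundle is a Bott bundle of size $L\ge4$, centred at a point $a=(0,y_a)$ of the vertical axis. For a vertex $v=(x,y)$ put $z=(y-y_a)+ix$ and $\vartheta=\frac\pi2\min(1,|z|/L)$, and define
\[q(v)=q_{a,L}(v)=\Bigl(\sin\vartheta,\ \frac z{|z|}\cos\vartheta\Bigr)\in\C^2\,,\]
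with $z/|z|=1$ if $z=0$. Let $Q(v)$ be the projection onto $\C q(v)$. It equals $Q_\infty=\operatorname{diag}(1,0)$ for $|z|\ge L$. As a map to the unit sphere of rank one projections, it is radial with polar angle $2\vartheta$, which gives $\|Q(v)-Q(v')\|\le\frac3L|v-v'|_\infty$. For the reflection $\sigma$ in the vertical axis we have $q(\sigma v)=\overline{q(v)}$. As always, $q$ and $Q$ are evaluated on an edge at its tail.

\begin{defn}
Let $J\colon\ell^2(\cE)\to\ell^2(\cE)\otimes\C^2$ be the isometry $J\delta_e=\delta_e\otimes q(e^-)$. The \emph{twist} of a bounded operator $A$ is $A^q=J^*(A\otimes1)J$, that is,
\[A^q(e,e')=\langle q(e^-),q(e'^-)\rangle\,A(e,e')\,.\]
Put $\gamma_e=\langle q(e^+),q(e^-)\rangle$, and let $\Gamma$ be the diagonal unitary with entries $\gamma_e/|\gamma_e|$. For self-adjoint $A$ we define
\[V_{a,L}(A)=e^{-iA^q}e^{iA}\,\Gamma\,.\]
\end{defn}

Note that $1-|\gamma_e|^2=\|Q(e^+)-Q(e^-)\|^2\le9/L^2$, so $\Gamma$ is well defined. Since $U^q=U\operatorname{diag}(\gamma_e)$, the linear map $\Phi(A)=A^q-A\Gamma$ satisfies
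\begin{equation}\label{eq:PhiU}
\|\Phi(U)\|\le9/L^2\,.
\end{equation}

\begin{lem}\label{lem:bulk}
Let $A$ be bounded and self-adjoint, and write $V(A)=V_{a,L}(A)$.
\begin{enumerate}
\item $V(A)-1$ is of trace class and $\det V(A)=-1$.
\item $\|V(A)-1\|\le\|[A\otimes1,Q]\|+\|\Phi(e^{iA})\|$.
\item $V(-\Theta A\Theta^{-1})=\Theta V(A)\Theta^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
The operator $A^q-A$ has finite rank and zero diagonal. By Duhamel's formula, $e^{-iA^q}e^{iA}-1$ is of trace class, and $\det(e^{-iA^q}e^{iA})=e^{-i\tr(A^q-A)}=1$.

It remains to compute $\det\Gamma$. We have $\gamma_{\sigma e}=\overline{\gamma_e}$, so mirror images cancel and only the edges on the axis contribute. There $q$ is real. The edge which joins the last vertex with $y<y_a$ to the next one has $\gamma_e=-\cos\frac\pi{2L}<0$. All other edges on the axis have $\gamma_e>0$. Hence $\det\Gamma=-1$.

For the second part, note that $(A\otimes1)J-JA^q=(1-Q)(A\otimes1)J$ has norm at most $\|[A\otimes1,Q]\|$. By Duhamel's formula the same bound holds for $(e^{iA}\otimes1)J-Je^{iA^q}$, and thus for $(e^{iA})^q-e^{iA^q}$. Now use $\|V(A)-1\|=\|e^{iA}\Gamma-e^{iA^q}\|$.

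The third part follows from $\Theta A^q\Theta^{-1}=(\Theta A\Theta^{-1})^q$ and $\Theta\Gamma\Theta^{-1}=\Gamma$.
\end{proof}

Let $Z(a,R)$ be the set of edges whose tail has sup-distance at most $R$ from $a$. Fix $\eta=10^{-4}$, and let $\cG(a,L)$ be the event $\far_{Z(a,4L),\eta L}(H)\le\eta$. By \eqref{eq:farH}, it fails with probability at most $C\varepsilon_L$, where
\begin{equation}\label{eq:epsilon}
\varepsilon_L=L^2\sum_{t\ge1}\frac{\tau_t(\eta L)}{t^2}\,.
\end{equation}

\begin{prop}\label{prop:invariance}
Assume that $\cG(a,L)$ holds.
\begin{enumerate}
\item The unitaries $V_{b,L'}(H)$ with $|b-a|\le L$ and $L\le L'\le2L$ are admissible and all have the same index.
\item If $A$ is self-adjoint, $\|A\|\le\pi$ and $\|(H-A)\chi_{Z(a,3L)}\|\le\eta$, then $V_{a,L}(A)$ is admissible and has this index too.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\beta=200\eta=\frac1{50}$. Let $f$ be a function which vanishes outside $Z(a,4L)$, is bounded by $1$ and has Lipschitz constant $3/L$. Lemma \ref{lem:commutator} with $r=\eta L$ gives
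\begin{equation}\label{eq:beta}
\|[H\otimes1,f]\|\le54\pi\eta+2\eta\le\beta\,.
\end{equation}

This applies to $f=Q_{b,L'}-Q_\infty$. Together with \eqref{eq:PhiU} and Lemma \ref{lem:bulk} it shows $\|V_{b,L'}(H)-1\|\le\beta+\frac9{16}<2$. The field $q_{b,L'}$ depends continuously on $(b,L')$, except that its value at a vertex changes sign when $b$ passes through this vertex. Such a change conjugates both $H^q$ and the polar part $U\Gamma$ of $U^q$ by the same diagonal unitary. So it conjugates $V_{b,L'}(H)=e^{-iH^q}U\Gamma$ and leaves the index unchanged. This proves the first part.

For the second part put $H_\theta=H+\theta(A-H)$ with $0\le\theta\le1$. As $Q-Q_\infty$ vanishes outside $Z(a,3L)$, we have
\[\|[H_\theta\otimes1,Q]\|\le\beta+2\eta\le2\beta\,.\]
Let $\chi=\chi_{Z(a,2L)}$. Choose a function $0\le\phi\le1$ with Lipschitz constant $1/L$ which equals $1$ on $Z(a,2L)$ and vanishes outside $Z(a,3L)$. For $|s|\le1$, estimate \eqref{eq:beta} yields
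\[\|(1-\phi)e^{isH}\chi\|\le\|[e^{isH},\phi]\|\le\beta\,.\]
Inserting $\phi+(1-\phi)$ into Duhamel's formula, we get
\[\|(e^{\pm iH_\theta}-e^{\pm iH})\chi\|\le\sup_{|s|\le1}\|(A-H)e^{isH}\chi\|\le\eta+2\pi\beta\le7\beta\,.\]

The map $\Phi$ has norm at most $2$ and annihilates operators of the form $(1-\chi)X(1-\chi)$. Hence $\|\Phi(X)\|\le2\|\chi X\|+2\|X\chi\|$ for all $X$. Applying this to $X=e^{iH_\theta}-U$ gives $\|\Phi(e^{iH_\theta})\|\le28\beta+\frac9{16}$. By Lemma \ref{lem:bulk},
\[\|V_{a,L}(H_\theta)-1\|\le30\beta+\tfrac9{16}<2\,.\]
So $\theta\mapsto V_{a,L}(H_\theta)$ is a path of admissible unitaries, and it is continuous in trace norm.
\end{proof}

\section{Dependence on distant phases}\label{sec:escape}

Unlike a scattering matrix, $H$ depends on all the phases. In order to apply Lemma \ref{lem:half}, we approximate it by a conditional expectation. In view of \eqref{eq:killing}, this requires a bound on the probability of leaving a large box at some intermediate time. We write
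\[\Sigma_T=\sum_{t=1}^T\frac{M_2(t)}{t^2}\,.\]

\begin{lem}\label{lem:escape}
Let $T\ge3$ and $R\ge16$, and let $Z$ contain all edges within distance $R$ of $e$. Then
\[1-\E\|(\E_ZU^t)\delta_e\|^2\le C\,\frac{|t|\,(\log T)^4\,\Sigma_T}{R^2}\qquad(1\le|t|\le T)\,.\]
\end{lem}
\begin{proof}
By Jensen's inequality, the left hand side increases when $Z$ is made smaller. If $Z$ is the ball of radius $R$ around $e$, then it does not depend on $e$, by transitivity. It therefore suffices to take $Z=Z(0,R/2)$ and to show that the sum of the left hand side over $e\in Z(0,R/4)$ is at most $C|t|(\log T)^4\Sigma_T$.

Let $K$ be one of the contractions $\chi_ZU$ and $U^*\chi_Z$ from \eqref{eq:killing}. For $t\ge1$ put $N_t=1-K^{*t}K^t$, so that $0\le N_t\le1$ and
\begin{equation}\label{eq:cocycle}
N_t=N_s+K^{*s}N_{t-s}K^s\qquad(0<s<t)\,.
\end{equation}
Let $n=\lceil\log T/\log\frac32\rceil$ and $\Delta=R/(8n)$. For $0\le j\le n$ let $\chi_j$ be the projection associated with $Z(0,\frac R2-2-j\Delta)$. The last of these sets still contains $Z(0,R/4)$. Define
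\[h_j(t)=\bigl(\E\|N_t^{1/2}\chi_j\|_2^2\bigr)^{1/2}\,,\]
which is non-increasing in $j$. We claim that, for a suitable absolute constant $C_0$,
\begin{equation}\label{eq:chain}
h_j(t)\le jB\sqrt t\quad\text{for }t\le\min\bigl(T,(\tfrac32)^j\bigr)\,,\qquad B=C_0\,n\,\Sigma_T^{1/2}\,.
\end{equation}
The case $j=n$ gives the required bound.

For $t=1$ the claim holds because $N_1\chi_0=0$. We proceed by induction on $j$ and let $t\ge2$. The interval $[t/3,2t/3]$ contains at least $t/4$ integers. So one of them, say $s$, satisfies $M_2(s)/s^2\le4\Sigma_T/t$, and hence $M_2(s)\le2t\Sigma_T$.

By Jensen's inequality, the entries of $K^s$ are dominated in mean square by those of $U^{\pm s}$. Thus
\[\E\|(1-\chi_{j-1})K^s\chi_j\|_2^2\le CR^2\tau_s(\Delta)\le CR^2\,\frac{M_2(s)}{\Delta^2}\le B^2t\,,\]
where the last step fixes $C_0$. Insert $\chi_{j-1}+(1-\chi_{j-1})$ in front of $K^s$ in \eqref{eq:cocycle}. Since $\|K\|\le1$, this gives
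\[h_j(t)^2\le h_{j-1}(s)^2+\bigl(h_{j-1}(t-s)+B\sqrt t\bigr)^2\,.\]
Both $s$ and $t-s$ are at most $(\frac32)^{j-1}$. The triangle inequality in the plane and the induction hypothesis now yield
\[h_j(t)\le\bigl(h_{j-1}(s)^2+h_{j-1}(t-s)^2\bigr)^{1/2}+B\sqrt t\le jB\sqrt t\,.\qedhere\]
\end{proof}

\begin{prop}\label{prop:local}
Let $T\ge3$, $L\ge4$ and $R\ge8L$, and put $H_a=\E_{Z(a,R)}H$. Then
\[\E\|(H-H_a)\chi_{Z(a,3L)}\|_2^2\le CL^2\Bigl(\frac{(\log T)^5\,\Sigma_T}{R^2}+\frac1T\Bigr)\,.\]
\end{prop}
\begin{proof}
Conditional expectations preserve the degree of a homogeneous polynomial. So \eqref{eq:Fourier} gives
\[\E\|(H-H_a)\delta_e\|^2=\sum_{t\ne0}\frac1{t^2}\Bigl(1-\E\|(\E_{Z(a,R)}U^t)\delta_e\|^2\Bigr)\,.\]
If $e\in Z(a,3L)$, then $Z(a,R)$ contains the ball of radius $R/2$ around $e$. Apply Lemma \ref{lem:escape} for $|t|\le T$, bound the bracket by $1$ for $|t|>T$, and sum over $e$.
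\end{proof}

\section{Application to transport}\label{sec:transport}

We now move the Bott bundle from one place to another by expanding it, translating it and shrinking it again. Proposition \ref{prop:local} shows that only about $\log\log T$ doublings are needed.

\begin{thm}\label{thm:diffusion}
There is $c>0$ such that for all sufficiently large $T$
\[\sum_{t=1}^T\frac{M_2(t)}{t^2}\ge c\,\frac{\log T}{\log\log T}\,.\]
In particular, $\limsup_{t\to\infty}M_2(t)\,t^{-1}\log\log t>0$.
\end{thm}
\begin{proof}
Let $T$ be large. We may assume $\Sigma_T\le\log T$, since otherwise there is nothing to prove. Let $k$ be the smallest integer with $2^k\ge3(\log T)^4$. We first show that the numbers \eqref{eq:epsilon} satisfy
\begin{equation}\label{eq:block}
\sum_{j=0}^k\varepsilon_{2^jL}\ge c\qquad\text{whenever }4\le L\le T^{1/4}\,.
\end{equation}

Put $R=L(\log T)^4$, and choose vertices $a,b$ on the vertical axis with $2R<|a-b|\le3R$. The sets $Z(a,R)$ and $Z(b,R)$ are disjoint. So $V_{a,L}(H_a)$ and $V_{b,L}(H_b)$ are independent.

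The map $\omega\mapsto\omega^*$ preserves the $\sigma$-algebra generated by the phases in $Z(a,R)$. Hence \eqref{eq:Hdual} also holds for $H_a$. By Lemma \ref{lem:bulk}, the unitary $V_{a,L}(H_a)$ has the same law as its conjugate by $\Theta$.

Let $\cG$ be the event that $\cG(a,2^jL)$ and $\cG(b,2^jL)$ hold for all $0\le j\le k$, and that
\[\|(H-H_a)\chi_{Z(a,3L)}\|\le\eta\,,\qquad\|(H-H_b)\chi_{Z(b,3L)}\|\le\eta\,.\]
Note that $\|H_a\|,\|H_b\|\le\pi$ and $|a-b|\le2^kL$. On $\cG$, Proposition \ref{prop:invariance} therefore shows that all of the following unitaries are admissible and have the same index:
\begin{gather*}
V_{a,L}(H_a),\quad V_{a,L}(H),\quad V_{a,2L}(H),\quad\dots,\quad V_{a,2^kL}(H),\\
V_{b,2^kL}(H),\quad\dots,\quad V_{b,2L}(H),\quad V_{b,L}(H),\quad V_{b,L}(H_b)\,.
\end{gather*}
By Lemma \ref{lem:half}, the event $\cG$ fails with probability at least $\frac12$. By \eqref{eq:farH} and Proposition \ref{prop:local}, it fails with probability at most
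\[C\sum_{j=0}^k\varepsilon_{2^jL}+C\bigl((\log T)^{-2}+T^{-1/2}\bigr)\,.\]
This proves \eqref{eq:block} for large $T$.

Now add up \eqref{eq:block} over all $L=4\cdot2^{n(k+1)}\le T^{1/4}$, $n=0,1,\dots$. There are at least $c\log T/\log\log T$ such values. The scales which occur are distinct powers of two, and none of them exceeds $T^{1/2}$. Summing over all powers of two $L\le T^{1/2}$, we have
\[\sum_LL^2\tau_t(\eta L)\le\tfrac43\min\bigl(\eta^{-2}M_2(t),\,T\bigr)\,,\]
because the sum of $L^2$ over the powers of two $L\le x$ is at most $\frac43x^2$. We use the first bound for $t\le T$ and the second for $t>T$, and obtain
\[c\,\frac{\log T}{\log\log T}\le\sum_L\varepsilon_L\le\tfrac43\bigl(\eta^{-2}\Sigma_T+1\bigr)\,.\]
This is the first assertion. The second follows because $\sum_{3\le t\le T}(t\log\log t)^{-1}$ is asymptotic to $\log T/\log\log T$.
\end{proof}

Finally, Theorem \ref{thm:conductance} gives a bound at every time, because a definite part of the transmission through $A_\ell$ takes place within $O(\ell^2)$ steps.

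\begin{thm}\label{thm:moments}
For every $p>3$ there is $c_p>0$ such that
\[\frac1T\sum_{t=1}^TM_p(t)\ge c_p\,T^{(p-3)/2}\qquad\text{for all }T\ge1\,.\]
\end{thm}
\begin{proof}
Let $\Lambda=A_\ell$, $K=\chi_{\Lambda^\circ}U\chi_{\Lambda^\circ}$ and $F=\chi_{\Lambda^\circ}U\chi_{\partial^-\Lambda}$. From $KK^*+FF^*\le\chi_{\Lambda^\circ}$ we get $\sum_{n\ge0}K^nFF^*K^{*n}\le\chi_{\Lambda^\circ}$. Taking traces gives
\[\sum_{n\ge0}\|K^nF\|_2^2\le|\Lambda^\circ|\le50\ell^2\,.\]
The terms are non-increasing, so $\|K^{N-1}F\|_2^2\le50\ell^2/N$ for every $N\ge1$.

Let $W^{(n)}$ be the $n$-th term of \eqref{eq:W}. It is the amplitude lost in step $n+1$, so $\sum_{n\ge N}\|W^{(n)}\|_2^2=\|K^{N-1}F\|_2^2$. The $W^{(n)}$ are orthogonal in $L^2(\omega)$, entry by entry. For $N=10^9\ell^2$, Theorem \ref{thm:conductance} thus implies
\[\sum_{n<N}\ \sum_{a\text{ inner}}\ \sum_{b\text{ outer}}\E|W^{(n)}(b,a)|^2\ge5\cdot10^{-8}\,.\]

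The polynomial $\omega_bW^{(n)}(b,a)$ consists of those terms of $U^{n+1}(b,a)$ which have degree one in $\omega_b$ and contain no other phase outside $\Lambda^\circ$. Hence $\E|W^{(n)}(b,a)|^2\le w_{n+1}(b,a)$. There are at most $6\ell$ entering inner links $a$, and $d(a,b)\ge\ell$. It follows that
\[\sum_{t\le10^9\ell^2}M_p(t)\ge\ell^p\sum_{t\le10^9\ell^2}\tau_t(\ell)\ge c\,\ell^{p-1}\,.\]
For $T\ge10^9$ take $\ell=\lfloor(10^{-9}T)^{1/2}\rfloor$. The smaller values of $T$ are covered by decreasing $c_p$, since $M_p(1)=1$.
\end{proof}

\end{document}
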